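\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Persistence of viscous shock profiles under discretization:\\ existence for every speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every sufficiently weak Lax shock of a strictly hyperbolic system of conservation laws has a discrete shock profile, for any dissipative conservative difference scheme of first order. The threshold on the strength does not depend on the speed. Earlier constructions for systems require the speed, measured in cells per time step, to be rational or Diophantine. We treat the profile equation as a perturbation of an ODE by advanced and delayed terms, and reduce existence to three polynomial inequalities whose coefficients contain no small divisors. The profiles are smooth and asymptotically stable under perturbations of zero mass. Their tails are always square integrable, and decay rapidly at Diophantine speeds. An example shows that at certain Liouville speeds no profile has bounded variation, or tails in $L^p$ for any $p<2$.
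\end{abstract}

\section{Introduction}\label{sec:intro}

The purpose of this paper is to construct traveling waves of conservative difference schemes, with no arithmetic condition on their speed. Given a strictly hyperbolic system, a genuinely nonlinear field and a dissipative first order scheme, we obtain (a) a threshold below which every Lax shock is represented by an exact traveling wave of the scheme, and (b) a bound on the distance from this wave to a viscous profile. Such waves are called discrete shock profiles. They describe how a scheme resolves a shock, and the question of their existence goes back to Lax \cite{Lax54}.

Let $\eta$ be the speed of the shock in cells per time step. A profile solves an equation coupling its value at $x-\eta$ to its values at several integer translates of $x$. For rational $\eta$ this is a finite dimensional recursion, whose dimension grows with the denominator. For irrational $\eta$ there is no such reduction, and the linearized equation has small divisors.

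For monotone approximations of scalar laws, comparison arguments give profiles at all speeds \cite{Jen74,Ser07}. For systems, Majda and Ralston \cite{MR79} constructed profiles of weak shocks at rational speeds, with a threshold depending on the denominator, and Michelson \cite{Mic84} extended this to third order schemes. Liu and Yu \cite{LY99a,LY99b} proved existence and stability under a Diophantine condition on $\eta$. There were reasons to doubt that arithmetic conditions could be removed. Serre \cite{Ser96} found an obstruction to families of profiles of bounded variation depending regularly on the shock, and Baiti, Bressan and Jenssen \cite{BBJ06} showed that nearly rational speeds produce long oscillating tails. The existence problem is discussed at length in \cite{Ser07}. These difficulties are absent for semi-discrete schemes \cite{Ben98} and for the stationary profiles studied in \cite{Coe23}. To the best of our knowledge, existence for all weak shocks of a general system has remained open, even for the Lax--Friedrichs scheme.

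Our strategy comes from the work of Gimeno, Lessard, Mireles James and Yang \cite{GLMY21}, which builds on \cite{YGL21} and concerns periodic orbits of ODEs under state-dependent delayed perturbations. Those authors avoid any phase space for the functional equation. They solve an invariance equation for the single orbit of interest, using an operator which preserves bounds on derivatives and contracts in the lowest norm, and they express both properties as polynomial inequalities. We do the same for the heteroclinic orbit of the viscous profile ODE. The main task is to find norms in which the coefficients of the polynomials are independent of the arithmetic of $\eta$.

The outcome is Theorem~\ref{thm:exist}, which gives a profile for every weak shock. It covers all Liouville speeds, and all rational speeds with a single threshold. Theorem~\ref{thm:stable} proves stability, and Theorem~\ref{thm:tails} shows that the class in which we find the profiles is optimal.

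\begin{remark}[Small divisors]
The following heuristic explains our norms. Consider a field with speed $a\ne\eta$ and numerical viscosity $b$, and suppose that $2\pi k\eta$ equals a small number $\tau$ modulo $2\pi$. At the frequency $2\pi k+\zeta$, the response to a perturbation of the flux is roughly
\[
\frac{i\zeta}{i((a-\eta)\zeta-\tau)+b\zeta^2}.
\]
This function has a peak of height $|\tau|^{-1}$ and width $\tau^2$, so its local $L^2$ norm stays bounded as $\tau\to0$. We therefore expect the inverse to map integrable sources to square integrable solutions. A quadratic nonlinearity maps these back to integrable sources.
\end{remark}

\begin{remark}[Origin of the estimates]
Resolvent bounds from $L^1$ to $L^2$ were used by G.~Kreiss and H.-O.~Kreiss \cite{KK98} for the stability of viscous shocks. We prove our bound by Goodman's weighted energy method \cite{Goo86}, which was applied to discrete shocks in \cite{LX93}. We combine it with a symmetrizer in the manner of \cite{Kre64}, and with a movable weight of the kind familiar from Kato's local smoothing estimate. The example in Theorem~\ref{thm:tails} is a triangular system of the type used in \cite{BBJ06}, built on an exactly solvable scheme from \cite{Lax54}.
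\end{remark}

In Section~\ref{sec:form} we set up the fixed point problem and derive the polynomial inequalities. Section~\ref{sec:verif} estimates their coefficients and solves them. Section~\ref{sec:shocks} states the main theorems and completes their proofs, and Section~\ref{sec:concl} lists what remains open. No step uses a computer.

\section{The Profile Equation and the Polynomial Inequalities}\label{sec:form}

Consider a smooth system $\partial_tu+\partial_xf(u)=0$ with $u\in\R^d$, and rescale time so that $\Delta t=\Delta x$. For a function $u$ on $\R$, or on a lattice $\Lambda=\theta+\Z$, put
\[
\nabla u(x)=u(x)-u(x-1),\qquad \cF[u](x)=F(u(x-r),\dots,u(x+r)).
\]
The numerical flux $F$ is $C^\infty$ and satisfies $F(u,\dots,u)=f(u)$. The scheme is
\[
u^{m+1}=\cG[u^m],\qquad \cG[u]=u-\nabla\cF[u].
\]
Write $Su(x)=u(x-\eta)$. A \emph{profile} is a bounded measurable function $U\colon\R\to\R^d$ such that
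\begin{equation}\label{profile}
SU=\cG[U],\qquad U(\pm\infty)=u_\pm .
\end{equation}
Then $u^m_j=U(\theta+j-m\eta)$ solves the scheme for every $\theta$.

Let $\partial_lF$, $|l|\le r$, be the derivative of $F$ in the argument $u(x+l)$. The amplification matrix at a constant state $u$ is
\[
G_u(\xi)=I-(1-e^{-i\xi})\sum_l\partial_lF(u,\dots,u)e^{il\xi}.
\]
We make two assumptions at a reference state $u_*$.
\begin{enumerate}
\item[(H1)] \emph{The eigenvalues $a_1,\dots,a_d$ of $df(u_*)$, listed in any order, are real and distinct. The derivative of $a_1$ along its eigenvector is nonzero.}
\item[(H2)] \emph{For some $c>0$, the spectral radius of $G_{u_*}(\xi)$ is at most $1-c\xi^2$ for $|\xi|\le\pi$.}
\end{enumerate}
A \emph{Lax shock} is a triple $(u_-,u_+,\eta)$, with $u_\pm$ near $u_*$, such that
\[
f(u_+)-f(u_-)=\eta(u_+-u_-),\qquad a_1(u_-)>\eta>a_1(u_+).
\]
Its strength is $\ep=\frac12(a_1(u_-)-a_1(u_+))$. All solutions that we construct stay near $u_*$, so in constructing them we may assume that $F$ has compact support.

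An \emph{approximate profile} is a smooth function $\bar U$ with limits $u_\pm$ such that
\[
S\bar U-\cG[\bar U]=\nabla E,
\]
where $\bar U'$ and $E$ are Schwartz functions. Define
\begin{gather*}
A_l(x)=\partial_lF(\bar U(x-r),\dots,\bar U(x+r)),\qquad \cA v(x)=\sum_lA_l(x)v(x+l),\\
\cN(v)=\cF[\bar U+v]-\cF[\bar U]-\cA v,\qquad \cT z=z-\cA\nabla z .
\end{gather*}
If $(S-\cT)z=-E-\cN(\nabla z)$, then $U=\bar U+\nabla z$ satisfies $SU=\cG[U]$.

Let $\|\cdot\|$ be the norm of $L^2(\R)$. With $I_j=[j,j+1)$, set
\[
[g]_1=\sum_{j\in\Z}\|g\|_{L^2(I_j)},\qquad [z]_\infty=\sup_{j\in\Z}\|z\|_{L^2(I_j)} .
\]
The Sobolev inequality on each $I_j$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{product}
\sum_j\sup_{I_j}|v|^2\le2\|v\|_{H^1}^2,\qquad [vw]_1\le\sqrt2\,\|v\|_{H^1}\|w\| .
\end{equation}
Our nondegeneracy condition on $\bar U$ is the following.
\begin{enumerate}
\item[(L)] \emph{For every $\rho>1$ the operator $\rho S-\cT$ is invertible on $L^2(\R)$, and $\cR_\rho=\nabla(\rho S-\cT)^{-1}$ satisfies $\|\cR_\rho g\|\le M[g]_1$ with $M$ independent of $\rho$.}
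\end{enumerate}
We will find a fixed point of
\[
\Gamma_\rho(v)=-\cR_\rho\bigl(E+\cN(v)\bigr)
\]
and then let $\rho$ decrease to $1$.

\subsection{Construction of the polynomials $P_0$, $P_1$ and $\mu$}

Write $w^\#(x)=\sum_l|w(x+l)|$, where $l$ runs over a fixed finite range, large enough for all stencils that occur. Let $\cA^{(j)}$ be the operator with coefficients $A_l^{(j)}$. By Taylor's formula,
\begin{equation}\label{pointN}
\begin{gathered}
|\cN(v)-\cN(\tilde v)|\le C(v^\#+\tilde v^\#)(v-\tilde v)^\#,\\
|\cN(v)'|\le Cv^\#\bigl((v')^\#+(\bar U')^\#\bigr),\qquad |\cA'w|\le C(\bar U')^\#w^\# .
\end{gathered}
\end{equation}
Suppose that $\|v\|,\|\tilde v\|\le\beta_0$ and $\|v'\|,\|\tilde v'\|\le\beta_1$. Put $\beta=\beta_0+\beta_1$ and $C_U=\|\bar U'\|_{H^1}$. By \eqref{product}, there is a constant $C_F$, depending only on $F$, such that
\begin{equation}\label{boundN}
\begin{gathered}
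[\cN(v)-\cN(\tilde v)]_1\le C_F\beta\|v-\tilde v\|,\\
[\cN(v)']_1\le C_F(\beta\beta_1+C_U\beta_0),\qquad [\cA'w]_1\le C_FC_U\|w\| .
\end{gathered}
\end{equation}
After enlarging $C_F$, independently of $s$, we also have
\begin{equation}\label{highN}
[\cN(v)^{(s)}]_1\le C_F\beta\|v^{(s)}\|+c_s,\qquad s\ge2,
\end{equation}
where $c_s$ depends only on $s$, $F$, $\bar U$ and a bound for $\|v\|_{H^{s-1}}$.

To see this, note that the terms of $\cN(v)^{(s)}$ containing $v^{(s)}$ add up to $(d\cF[\bar U+v]-\cA)v^{(s)}$, which is at most $Cv^\#(v^{(s)})^\#$. Every other term is bounded by a product of at least two factors $(v^{(j)})^\#$, with $0\le j<s$ and total order at most $s$. If $s\ge3$, at most one factor has order $s-1$, and \eqref{product} bounds the term by $c_s$. If $s=2$, the only exception is the product of two first derivatives, which contributes at most $C\beta_1(\beta_1+\|v''\|)$.

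The polynomials are
\begin{align*}
P_0(\beta_0,\beta_1)&=M\bigl([E]_1+C_F\beta\beta_0\bigr),\\
P_1(\beta_0,\beta_1)&=M\bigl([E']_1+C_F\beta\beta_1+2C_FC_U\beta_0\bigr),\\
\mu(\beta_0,\beta_1)&=MC_F\beta .
\end{align*}

\begin{theorem}\label{thm:apost}
Let $\bar U$ be an approximate profile satisfying \textup{(L)}. Suppose that $\beta_0,\beta_1>0$ satisfy
\begin{equation}\label{ineqs}
P_0\le\beta_0,\qquad P_1\le\beta_1,\qquad \mu<1 .
\end{equation}
Then there is a profile $U=\bar U+v$ with $v\in H^s(\R)$ for all $s$, $\|v\|\le\beta_0$ and $\|v'\|\le\beta_1$.
\end{theorem}

\begin{proof}
The coefficients of $\cT$ have bounded derivatives. Taking difference quotients, we see that $(\rho S-\cT)^{-1}$ preserves each $H^s$, and that
\begin{equation}\label{commute}
(\cR_\rho g)^{(s)}=\cR_\rho\Bigl(g^{(s)}-\sum_{j=1}^s\binom sj\cA^{(j)}(\cR_\rho g)^{(s-j)}\Bigr).
\end{equation}
If $\|v\|\le\beta_0$ and $\|v'\|\le\beta_1$, then (L), \eqref{boundN} and \eqref{commute} give first $\|\Gamma_\rho(v)\|\le P_0\le\beta_0$ and then $\|\Gamma_\rho(v)'\|\le P_1\le\beta_1$.

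Suppose that bounds $\beta_0,\dots,\beta_{s-1}$ on the derivatives of order less than $s$ are preserved by all $\Gamma_\rho$. For $v\in H^s$ obeying these bounds, \eqref{highN} and \eqref{commute} give
\[
\|\Gamma_\rho(v)^{(s)}\|\le\mu\|v^{(s)}\|+c_s',
\]
with $c_s'$ independent of $v$ and $\rho$. So the bound $\beta_s=c_s'/(1-\mu)$ is preserved too. By induction, every $\Gamma_\rho$ maps
\[
\mathcal E=\{v:\ \|v^{(s)}\|\le\beta_s\ \text{for all } s\ge0\}
\]
into itself. This set is nonempty and closed in $L^2$. By \eqref{boundN}, $\Gamma_\rho$ contracts the $L^2$ distance on it by the factor $\mu$.

Let $v_\rho$ be the fixed point. Then $v_\rho=\nabla z$ with $(\rho S-\cT)z=-E-\cN(v_\rho)$. Applying $\nabla$ yields
\[
S(\bar U+v_\rho)-\cG[\bar U+v_\rho]=(1-\rho)Sv_\rho .
\]
Along a sequence $\rho\downarrow1$, the functions $v_\rho$ converge locally uniformly, and weakly in each $H^s$, to some $v\in\mathcal E$. Hence $U=\bar U+v$ satisfies $SU=\cG[U]$. Since $v\in H^1$ tends to zero at infinity, $U$ has the limits $u_\pm$.
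\end{proof}

\section{Verification of the Hypotheses}\label{sec:verif}

We now take as input a weak Lax shock, under (H1) and (H2). The verification has three steps.
\begin{enumerate}
\item Build $\bar U$ from the viscous profile, and bound $[E]_1$, $[E']_1$ and $C_U$.
\item Prove (L) and bound $M$.
\item Choose $\beta_0$ and $\beta_1$ satisfying \eqref{ineqs}.
\end{enumerate}

Both assumptions hold with uniform constants near $u_*$; see Appendix~\ref{app}. We make an affine change of the variable $u$, uniformly bounded together with its inverse, and subtract a constant from $F$, so that
\[
u_-=0,\qquad f(0)=0,\qquad df(0)=\mathsf a^0=\diag(a_1^0,\dots,a_d^0),\qquad \partial_{u_1}a_1(0)=1 .
\]
Then $\partial_{u_1}^2f_1(0)=1$. Lax's expansion of the shock curve \cite{Lax57} reads
\begin{equation}\label{lax}
u_+=-2\ep\mathbf e_1+O(\ep^2),\qquad \eta=a_1^0-\ep+O(\ep^2),
\end{equation}
where $\mathbf e_1$ is the first basis vector. Throughout this section the constants $c$ and $C$, and those implied by $O(\cdot)$, are independent of the shock.

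\subsection{The Unperturbed System}

Put $A_l^0=\partial_lF(0,\dots,0)$ and
\[
B=-\tfrac12(a_1^0)^2I-\sum_l\bigl(l-\tfrac12\bigr)A_l^0,\qquad b=B_{11}.
\]
The first eigenvalue of $G_0(\xi)$ is $1-ia_1^0\xi-(b+\frac12(a_1^0)^2)\xi^2+O(\xi^3)$. Its squared modulus is $1-2b\xi^2+O(\xi^3)$, so (H2) gives $b\ge c$.

The unperturbed ODE is the profile equation of the viscous Burgers equation. The equation and its heteroclinic orbit are
\begin{equation}\label{ode}
b\chi'=\ep\chi(1-\chi),\qquad \chi(x)=\bigl(1+e^{-\ep x/b}\bigr)^{-1}.
\end{equation}
Let $\psi=\chi'$. Then $\int\psi=1$, $0<\psi\le C\ep$ and $|\psi^{(j)}|\le C_j\ep^j\psi$. In particular $\psi(x+t)=(1+O(\ep))\psi(x)$ for bounded $t$.

The vector $b\,\partial_{u_1}^2f(0)-B\mathbf e_1$ has zero first component. So there is a vector $w=O(1)$ with
\begin{equation}\label{w}
(\mathsf a^0-a_1^0)w=2\bigl(b\,\partial_{u_1}^2f(0)-B\mathbf e_1\bigr).
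\end{equation}
Define
\[
V=\chi u_++\ep\psi w,\qquad \bar U(x)=\int_{x-1}^xV,\qquad E(x)=\cF[\bar U](x)-\int_{x-\eta}^xV .
\]

\begin{lemma}\label{lem:res}
The function $\bar U$ is an approximate profile, and
\[
[E]_1+[E']_1\le C\ep^2,\qquad C_U+\|\bar U-\chi u_+\|_{H^1}\le C\ep^{3/2}.
\]
\end{lemma}

\begin{proof}
Since $\nabla\int_{x-\eta}^xV=\bar U-S\bar U$, we have $\nabla E=S\bar U-\cG[\bar U]$. By \eqref{lax},
\begin{equation}\label{Uprime}
V',\ \bar U'=-2\ep\psi\mathbf e_1+O(\ep^2\psi),\qquad V'',\ \bar U''=O(\ep^2\psi).
\end{equation}
Also $\bar U(x+l)=V(x)+(l-\frac12)V'(x)+O(\ep^2\psi)$. Taylor expansion now gives
\[
E=f(V)-\eta V-BV'+O(\ep^2\psi).
\]
Using $f(u_+)=\eta u_+$ and \eqref{ode}, we find
\begin{align*}
f(V)-\eta V&=f(\chi u_+)-\chi f(u_+)+\ep\psi(\mathsf a^0-a_1^0)w+O(\ep^2\psi),\\
f(\chi u_+)-\chi f(u_+)&=-\tfrac12\chi(1-\chi)\bigl(d^2f(0)[u_+,u_+]+O(\ep^3)\bigr)\\
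&=-2b\ep\psi\,\partial_{u_1}^2f(0)+O(\ep^2\psi).
\end{align*}
The terms of order $\ep\psi$ in $E$ cancel by \eqref{w}, so $E=O(\ep^2\psi)$. Differentiating the definition of $E$ gives
\[
E'=-2\ep\psi(\mathsf a^0-\eta)\mathbf e_1+O(\ep^2\psi)=O(\ep^2\psi).
\]
All higher derivatives of $E$ and $\bar U$ decay exponentially. Finally, $\bar U-\chi u_+$ and its derivative are $O(\ep\psi)$. The lemma follows from $[\psi]_1\le C$ and $\|\psi\|\le C\ep^{1/2}$.
\end{proof}

\subsection{Computation of the Bounds}

Let $\|\cdot\|_\Lambda$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $\ell^2(\Lambda;\R^d)$. Let $G$ be the difference operator with symbol $G_0(\xi)$. Lemma~\ref{lem:symm} provides a difference operator $J$, with finite stencil and constant real coefficients, whose symbol equals $I$ at $\xi=0$, and for which
\begin{equation}\label{symm}
c\|\zeta\|_\Lambda\le\|J\zeta\|_\Lambda\le C\|\zeta\|_\Lambda,\qquad
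\|JG\zeta\|_\Lambda^2\le\|J\zeta\|_\Lambda^2-c\|\nabla\zeta\|_\Lambda^2 .
\end{equation}

\subsubsection{Bounds on One Step of the Scheme}

The next estimate controls $z$ near an arbitrary point $y$, however far $y$ is from the shock.

\begin{lemma}\label{lem:energy}
Let $\ep$ be small. For each $y\in\R$ there is a matrix function $K$ on $\R$, with $|K-I|\le\frac12$, such that for every lattice $\Lambda$ and all $z,g\in\ell^2(\Lambda)$,
\begin{multline}\label{energy}
\|J(SK)(\cT z+g)\|_\Lambda^2+c\|\nabla z\|_\Lambda^2+c\ep|z(x_y)|^2\\
\le\|JKz\|_\Lambda^2+C\sum_\Lambda|g|\bigl(|g|+z^\#\bigr).
\end{multline}
Here $x_y$ is the point of $\Lambda$ in $[y,y+1)$, and $SK$ denotes multiplication by $K(\cdot-\eta)$. The constants do not depend on $y$ or $\Lambda$.
\end{lemma}

\begin{proof}
All operators involved have finite stencils and bounded coefficients. By expanding the square, we may therefore assume that $g=0$.

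\emph{Step 1: the weight.} Let $\kappa>0$ be a small constant. It is fixed in Step 4, and until then the implied constants do not depend on it. Put
\begin{gather*}
\psi_y(x)=\kappa^2\psi(\kappa(x-y)),\qquad \sigma=2\chi-1,\\
\gamma=\ep^{1/2}\psi+\psi_y,\qquad \omega=\ep(\psi+\psi_y),\qquad \nu=\ep^{1/2}+\kappa .
\end{gather*}
Then $\int\psi_y=\kappa$, $\psi_y\le C\kappa^2\ep$ and $|\psi_y'|\le C\kappa\ep\psi_y$. The functions $\gamma$ and $\omega$ change by bounded factors over bounded distances.

Choose a smooth matrix $L(u)$ with $L(0)=I$ and $L\,df\,L^{-1}=\diag(a_i)$. We write $a_i(x)$ for $a_i(\bar U(x))$, and $\mathsf a=\diag(a_i(x))$. Define $\varphi_i$ by $\varphi_i(-\infty)=0$ and
\[
\varphi_1'=\sigma\psi_y,\qquad \varphi_i'=-\sgn(a_i^0-a_1^0)\,\gamma\quad(i\ge2),
\]
and set $K=\diag(e^{\varphi_i})L(\bar U)$. The bounds on $\psi$ and $\psi_y$, together with \eqref{Uprime}, give
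\begin{equation}\label{K}
\begin{gathered}
K=I+O(\nu),\qquad K'K^{-1}=\diag(\varphi_i')+O(\ep\psi)=O(\gamma),\\
\gamma^2\le C\nu^2\omega,\qquad K''=O(\nu\omega).
\end{gathered}
\end{equation}
Let $\zeta=Kz$ and
\[
\cD=\|\nabla\zeta\|_\Lambda^2+\sum_\Lambda\omega|\zeta|^2 .
\]
Note that $\|\gamma\zeta\|_\Lambda^2\le C\nu^2\cD$.

\emph{Step 2: the conjugated operator.} Write $\cT z(x)=\sum_lT_l(x)z(x+l)$. From the definition of $\cT$,
\[
\sum_lT_l=I,\qquad \sum_llT_l=-\sum_lA_l=-df(\bar U)+O(\ep\psi).
\]
The operator $(SK)\cT K^{-1}$ has coefficients $C_l(x)=K(x-\eta)T_l(x)K(x+l)^{-1}$. They differ from those of $G$ by $O(\nu)$, and $C_l'=O(\gamma)$. Expanding $K$ about $x$ and using \eqref{K}, we obtain
\[
\sum_lC_l=I+(\mathsf a-\eta)K'K^{-1}+O(\nu\omega),\qquad \sum_llC_l=-\mathsf a+O(\gamma).
\]
The expression $\zeta(x+l)-\zeta(x)-l\nabla\zeta(x)$ is a fixed linear combination of translates of $\nabla^2\zeta$. Hence $(SK)\cT z=G\zeta+N\zeta$, where
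\[
N\zeta=N_0\zeta+N_1\nabla\zeta+\sum_lN_{2,l}\,\nabla^2\zeta(\cdot+l)
\]
and
\begin{gather*}
N_0=(\mathsf a-\eta)K'K^{-1}+O(\nu\omega),\qquad N_1=\mathsf a^0-\mathsf a+O(\gamma),\\
N_{2,l}=O(\nu),\qquad N_{2,l}'=O(\gamma).
\end{gather*}
It follows that $\|N\zeta\|_\Lambda^2\le C\nu^2\cD$. The symbol of $J^*JG-I$ vanishes at $\xi=0$, so $\|(J^*JG-I)\zeta\|_\Lambda\le C\|\nabla\zeta\|_\Lambda$. With \eqref{symm}, this gives
\begin{equation}\label{square}
\|J(G+N)\zeta\|_\Lambda^2\le\|J\zeta\|_\Lambda^2-c\|\nabla\zeta\|_\Lambda^2+2\langle\zeta,N\zeta\rangle+C\nu\cD .
\end{equation}

\emph{Step 3: the sign of $\langle\zeta,N\zeta\rangle$.} Let $\zeta^\perp=(\zeta_2,\dots,\zeta_d)$. After one summation by parts, the terms with $N_{2,l}$ are bounded by
\[
C\nu\|\nabla\zeta\|_\Lambda^2+C\|\gamma\zeta\|_\Lambda\|\nabla\zeta\|_\Lambda\le C\nu\cD .
\]
The $O(\gamma)$ part of $N_1$ obeys the same bound. For the diagonal part of $N_1$, we use $2\zeta_i\nabla\zeta_i=\nabla(\zeta_i^2)+(\nabla\zeta_i)^2$, sum by parts, and apply \eqref{Uprime}:
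\begin{align*}
2\langle\zeta,N_1\nabla\zeta\rangle
&\le\sum_\Lambda\sum_i\bigl(a_i(x+1)-a_i(x)\bigr)\zeta_i^2+C\nu\cD\\
&\le\sum_\Lambda\bigl(-2\ep\psi\zeta_1^2+C\ep\psi|\zeta^\perp|^2\bigr)+C\nu\cD .
\end{align*}

We turn to $N_0$. By \eqref{lax}, $a_1-\eta=-\ep\sigma+O(\ep^2)$. Since $\ep(1-\sigma^2)=4b\psi$ and $\psi\psi_y\le C\kappa^2\omega$, we have
\[
(a_1-\eta)\varphi_1'=-\ep\psi_y+O(\nu\omega),\qquad (a_i-\eta)\varphi_i'\le-c\gamma\quad(i\ge2).
\]
The $O(\ep\psi)$ part of $K'K^{-1}$ contributes $O(\ep^2\psi)$ to the first row of $N_0$ and $O(\ep\psi)$ to the other rows. Collecting terms,
\[
2\langle\zeta,N\zeta\rangle\le\sum_\Lambda\bigl(-2\omega\zeta_1^2-c\gamma|\zeta^\perp|^2+C\ep\psi|\zeta^\perp||\zeta|\bigr)+C\nu\cD .
\]
Now $C\ep\psi|\zeta^\perp||\zeta|\le\frac c2\gamma|\zeta^\perp|^2+C'\ep^{3/2}\psi|\zeta|^2$, and $\gamma\ge\ep^{-1/2}\omega$. For small $\ep$ we conclude that
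\[
2\langle\zeta,N\zeta\rangle\le-2\sum_\Lambda\omega|\zeta|^2+C\nu\cD .
\]

\emph{Step 4: conclusion.} Fix $\kappa$ small, and let $\ep$ be small. Then $|K-I|\le\frac12$, and \eqref{square} becomes
\[
\|J(SK)\cT z\|_\Lambda^2+c\cD\le\|JKz\|_\Lambda^2 .
\]
By \eqref{K}, $\|\nabla z\|_\Lambda^2\le C\cD$. Let $n=\lceil1/\ep\rceil$. On $[y,y+n]$ we have $\omega\ge\ep\psi_y\ge c\ep^2$. Comparing $z(x_y)$ with $z(x_y+j)$ and averaging over $0\le j<n$, we get
\[
|z(x_y)|^2\le\frac2n\sum_{j=0}^{n-1}|z(x_y+j)|^2+2n\|\nabla z\|_\Lambda^2\le C\ep^{-1}\cD .
\]
This proves \eqref{energy}.
\end{proof}

\subsubsection{Bounds on the Inverse}

\begin{lemma}\label{lem:L}
For small $\ep$, condition \textup{(L)} holds with $M=C\ep^{-1/2}$.
\end{lemma}

\begin{proof}
We integrate \eqref{energy} over the lattices $\theta+\Z$, $0\le\theta<1$, which turns lattice sums into integrals over $\R$. The shift $S$ is an isometry of $L^2(\R)$ and commutes with $J$. The case $g=0$ thus shows that $S^{-1}\cT$ does not increase the equivalent norm $\|JKz\|$. So $\rho S-\cT$ is invertible for $\rho>1$, by a Neumann series.

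Let $[g]_1<\infty$, and let $z\in L^2$ solve $\rho Sz=\cT z+g$. The first term of the integrated inequality is $\rho^2\|JKz\|^2$, which is at least the first term on the right. Therefore
\[
\|\nabla z\|^2+\ep\|z\|_{L^2(y,y+1)}^2\le C\int|g|\bigl(|g|+z^\#\bigr)\le C[g]_1\bigl([g]_1+[z]_\infty\bigr).
\]
The weight no longer appears, and we may take the supremum over $y$. Since $[z]_\infty\le\|z\|<\infty$, Young's inequality gives
\[
\|\nabla z\|^2+\ep[z]_\infty^2\le C\ep^{-1}[g]_1^2 .\qedhere
\]
\end{proof}

\subsection{Solving the Inequalities}\label{sec:solve}

By Lemmas~\ref{lem:res} and~\ref{lem:L}, there is a constant $C_1$ such that $M([E]_1+[E']_1)\le C_1\ep^{3/2}$. Take $\beta_0=\beta_1=2C_1\ep^{3/2}$. Then
\[
P_0,\ P_1\le C_1\ep^{3/2}+C\ep^{5/2},\qquad \mu\le C\ep .
\]
Hence \eqref{ineqs} holds for all $\ep$ below a threshold that is independent of $\eta$.

\section{Profiles of Weak Lax Shocks}\label{sec:shocks}

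\subsection{Results}

We state three theorems, on existence, stability and decay. The first follows at once from Theorem~\ref{thm:apost}, Lemma~\ref{lem:res} and Section~\ref{sec:solve}. The other two are proved in the subsections below.

\begin{theorem}\label{thm:exist}
Assume \textup{(H1)} and \textup{(H2)}. There are a neighborhood $\mathcal U$ of $u_*$ and a constant $C$ such that every Lax shock $(u_-,u_+,\eta)$ with $u_\pm\in\mathcal U$ has a $C^\infty$ profile $U$. If $U_0=u_-+\chi\,(u_+-u_-)$, with $\chi$ as in \eqref{ode}, then $U-U_0\in H^s(\R)$ for all $s$, and
\[
\|U-U_0\|_{H^1}\le C\ep^{3/2}.
\]
\end{theorem}

\begin{theorem}\label{thm:stable}
After shrinking $\mathcal U$, there are $\delta,C>0$, independent of the shock, with the following property. Let $\theta\in\R$ and
\[
u_j^0=U(\theta+j)+z_j^0-z_{j-1}^0,\qquad \|z^0\|_{\ell^2}\le\delta .
\]
Then the solution of the scheme satisfies
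\[
\sum_{m\ge0}\sum_{j\in\Z}\bigl|u_j^m-U(\theta+j-m\eta)\bigr|^2\le C\|z^0\|_{\ell^2}^2 .
\]
In particular, its $\ell^2$ distance to the traveling wave tends to zero.
\end{theorem}

\begin{theorem}\label{thm:tails}
\textup{(a)} Suppose that $\dist(k\eta,\Z)\ge c_0k^{-\tau}$ for some $c_0,\tau>0$ and all $k\ge1$. Then the derivative of the profile in Theorem~\ref{thm:exist} is a Schwartz function. No relation between $\ep$, $c_0$ and $\tau$ is required.

\textup{(b)} Let $d=2$, $u_*=0$, $\cF[u]=f(u)$ and
\[
f(u)=\bigl(\phi(u_1),\ \tfrac14u_2+e^{u_1}\bigr),\qquad \phi(s)=\log\frac{1+e^s}2 .
\]
Then \textup{(H1)} and \textup{(H2)} hold with $a_1=\phi'(u_1)$. Consider a weak Lax shock whose speed is irrational and satisfies
\begin{equation}\label{liouville}
\liminf_{k\to\infty}\frac1k\log\dist(k\eta,\Z)=-\infty .
\end{equation}
No profile of this shock has bounded variation on $\R$. No profile differs from the step function with values $u_\pm$ by an element of $L^p(\R)$ with $1\le p<2$.
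\end{theorem}

The speeds in \eqref{liouville} form a dense $G_\delta$ set, and every speed near $\frac12$ is the speed of a weak shock of this system. So the square integrability in Theorem~\ref{thm:exist} cannot be improved in general.

\begin{remark}[Classical schemes]\label{rem:schemes}
For the upwind flux $\cF[u]=f(u)$, the eigenvalues of the amplification matrix have squared moduli $1-4a_i(1-a_i)\sin^2(\xi/2)$. So (H2) holds when all $a_i\in(0,1)$.

The Lax--Friedrichs scheme decouples into two staggered grids. A function $U$ is a profile for it exactly when $x\mapsto U(2x)$ is an upwind profile for the flux $\frac12(u+f(u))$ and the speed $\frac12(1+\eta)$. Thus Theorem~\ref{thm:exist} gives Lax--Friedrichs profiles for all weak shocks under (H1) and the strict CFL condition $|a_i|<1$.
\end{remark}

\begin{remark}[Regularity of the flux]
In the proofs of Theorems~\ref{thm:exist} and~\ref{thm:stable}, derivatives of $F$ beyond the second serve only to construct $\beta_s$ for $s\ge2$. If $f$ is smooth and $F$ is $C^2$, both theorems hold with a continuous profile and $U-U_0\in H^1$. This covers Godunov's scheme when $0<|a_i|<1$ and each field is genuinely nonlinear or linearly degenerate.
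\end{remark}

\subsection{Details of the Stability Proof}

We prove Theorem~\ref{thm:stable}. Write $U=\bar U+v$ and $\Lambda_m=\theta-m\eta+\Z$. Regard $z^0$ as a function on $\Lambda_0$, and define $z^m$ on $\Lambda_m$ by
\[
z^{m+1}(x-\eta)=\cT z^m(x)+g^m(x),\qquad g^m=\cN(v)-\cN(v+\nabla z^m).
\]
Applying $\nabla$ and using \eqref{profile}, we see that $u_j^m=(U+\nabla z^m)(\theta+j-m\eta)$. Let $x_{m,j}$ be the point of $\Lambda_m$ in $I_j$. For $n\ge1$ put
\[
X^2=\sum_{m<n}\|\nabla z^m\|_{\Lambda_m}^2,\quad Z^2=\sup_j\sum_{m<n}|z^m(x_{m,j})|^2,\quad Q=\max_{m<n}\|z^m\|_{\Lambda_m},
\]
and suppose that $Q\le1$. By \eqref{pointN},
\[
|g^m|\le C\bigl(v^\#+(\nabla z^m)^\#\bigr)(\nabla z^m)^\# .
\]
The Cauchy--Schwarz inequality, first in $m$ and then in $j$, together with \eqref{product}, gives
\[
\sum_{m<n}\sum_{\Lambda_m}v^\#(\nabla z^m)^\#(z^m)^\#\le C\|v\|_{H^1}XZ\le C\ep(X^2+\ep Z^2).
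\]
The remaining contributions to $\sum_{m<n}\sum_{\Lambda_m}|g^m|(|g^m|+(z^m)^\#)$ are at most $C(\ep+Q)X^2$.

The first term of \eqref{energy} on $\Lambda_m$ equals $\|JKz^{m+1}\|_{\Lambda_{m+1}}^2$, so these terms telescope when we sum over $m<n$. Taking the supremum over $y$, we obtain
\[
\|z^n\|_{\Lambda_n}^2+X^2+\ep Z^2\le C\|z^0\|_{\ell^2}^2+C(\ep+Q)(X^2+\ep Z^2).
\]
As long as $C(\ep+Q)\le\frac12$, this gives $\|z^n\|_{\Lambda_n}^2+X^2\le2C\|z^0\|_{\ell^2}^2$. For small $\ep$ and $\delta$, that condition therefore propagates by induction on $n$. Letting $n\to\infty$ proves the theorem. \qed

\subsection{The Tails at Diophantine Speeds}

We prove Theorem~\ref{thm:tails}(a). From now on constants may depend on the shock. We treat $x\to+\infty$, the other end being identical.

Let $\Delta(\xi)=e^{-i\eta\xi}I-G_{u_+}(\xi)$, and write $\xi=2\pi k+\zeta$ with $|\zeta|\le\pi$. By (H2) at $u_+$, we have $|\det\Delta(\xi)|\ge c\zeta^{2d}$. We also have
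\[
\Delta(\xi)=(e^{-2\pi ik\eta}-1)I+O(\zeta).
\]
For $k\neq0$, use the second fact when $|\zeta|\le c\dist(k\eta,\Z)$, and the first otherwise. This shows that $\Delta(\xi)^{-1}$ grows at most polynomially for $|\xi|\ge\pi$. Near zero, $\Delta(\xi)=i\xi(df(u_+)-\eta+O(\xi))$, and $df(u_+)-\eta$ is invertible. So $\mathfrak m(\xi)=i\xi\Delta(\xi)^{-1}$ is smooth, and each of its derivatives has polynomial growth.

Integrating \eqref{profile} gives
\begin{equation}\label{integrated}
\int_{x-1}^x\cF[U]-\int_{x-\eta}^xU=f(u_+)-\eta u_+ .
\end{equation}
Let $W$ be a smooth function equal to $0$ for $x\le0$ and to $U-u_+$ for $x\ge1$. It lies in every $H^s$. Let $\cA_+$ be the linearization of $\cF$ at $u_+$, and put
\[
h(x)=\int_{x-1}^x\cA_+W-\int_{x-\eta}^xW .
\]
Then $\widehat W=\mathfrak m\widehat h$. Given an integer $n\ge1$, choose $s$ so that $(1+\xi^2)^{-s}\mathfrak m$ and its first $n+1$ derivatives are integrable. We get
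\[
W=\mathfrak k*(1-\partial_x^2)^sh,\qquad |\mathfrak k(x)|\le C(1+|x|)^{-n-1}.
\]

Let $\alpha(R)=\sup_{x\ge R}|W(x)|$. For large $R$, \eqref{integrated} shows that $|h|\le C\alpha(R)^2$ on $[\frac32R,\infty)$. All derivatives of $h$ are bounded. The Landau--Kolmogorov interpolation inequality on this half-line therefore gives $|(1-\partial_x^2)^sh|\le C\alpha(R)^{3/2}$ there. Hence
\[
\alpha(2R)\le C\alpha(R)^{3/2}+CR^{-n}.
\]
Since $\alpha(R)\to0$, we have $\alpha(2R)\le2^{-n-1}\alpha(R)+CR^{-n}$ for large $R$. Iteration gives $\alpha(R)=O(R^{-n})$. As $n$ is arbitrary, interpolation gives the same decay for all derivatives of $W$. \qed

\subsection{The Tails at Liouville Speeds}

We prove Theorem~\ref{thm:tails}(b). The characteristic speeds at $0$ are $\frac12$ and $\frac14$, and $\phi''>0$. So (H1) holds, and (H2) follows from Remark~\ref{rem:schemes}. Let $(W,Y)$ be any profile. Let $s_->s_+$ be the limits of $W$, and put $\ell=s_--s_+$.

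\subsubsection{The first component}

Put
\[
\Phi(x)=e^{-s_-x}+e^{-s_+x},\qquad W_*(x)=\log\frac{\Phi(x-1)}{\Phi(x)}=\log\frac{e^{s_-}+e^{s_++\ell x}}{1+e^{\ell x}} .
\]
The numbers $\phi(s_\pm)-\eta s_\pm$ are equal, so $\Phi(x)+\Phi(x-1)$ is a constant multiple of $\Phi(x-\eta)$. It follows that $SW_*=W_*-\nabla\phi(W_*)$. The function $W_*$ decreases strictly from $s_-$ to $s_+$. We show that $W$ is a translate of it almost everywhere.

For $t\in\R$ let $D=W-W_*(\cdot+t)$ and $\Psi=|\phi(W)-\phi(W_*(\cdot+t))|$. Since $0<\phi'<1$,
\[
|D|-\nabla\Psi-|SD|\ge0,
\]
with strict inequality wherever $D(x)D(x-1)<0$. The integral of the left side over $[-R,R]$ reduces to boundary terms, which tend to zero as $R\to\infty$. So for almost every $x$ we have $D(x)D(x-1)\ge0$ for all rational $t$.

Consequently
\[
\vartheta(x)=\sup\{t:\ W_*(x+t)>W(x)\}\in[-\infty,\infty]
\]
is $1$-periodic almost everywhere. If $\vartheta$ were infinite on a lattice, then $W\le s_+$ or $W\ge s_-$ on that whole lattice, contrary to the limits of $W$. Thus $W(x)=W_*(x+\vartheta(x))$ almost everywhere. The profile equation now gives $\vartheta(x-\eta)=\vartheta(x)$. Since $\eta$ is irrational, $\vartheta$ is constant almost everywhere. After a translation, $W=W_*$.

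\subsubsection{The second component}

The equation for $Y$ is $SY-Y+\frac14\nabla Y=-\nabla e^{W_*}$. Its symbol
\[
\Delta(\xi)=e^{-i\eta\xi}-\tfrac34-\tfrac14e^{-i\xi}
\]
vanishes only at $\xi=0$, because $\eta$ is irrational. The derivative of $e^{W_*}$ is a nonzero multiple of $\cosh^{-2}(\ell x/2)$, whose Fourier transform is a multiple of $\xi/\sinh(\pi\xi/\ell)$. So away from zero the distribution $\widehat Y$ is a function, and
\[
|\widehat Y(\xi)|=\frac{C\,|1-e^{-i\xi}|}{|\Delta(\xi)|\,\sinh(\pi|\xi|/\ell)},\qquad C>0 .
\]

Suppose that $k\ge1$ and that $k\eta$ equals a small number $\delta_k$ modulo $1$. Then
\[
\Delta(2\pi k+\zeta)=i\bigl((\tfrac14-\eta)\zeta-2\pi\delta_k\bigr)+O(\delta_k^2+\zeta^2).
\]
On the interval $|\zeta-2\pi\delta_k/(\frac14-\eta)|\le\delta_k^2$ we therefore have
\[
|\widehat Y(2\pi k+\zeta)|\ge c\,e^{-2\pi^2k/\ell}\,|\delta_k|^{-1}.
\]
For $2<q\le\infty$ this yields
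\[
\|\widehat Y\|_{L^q(|\xi|\ge1)}\ge c\,e^{-2\pi^2k/\ell}\,|\delta_k|^{2/q-1}.
\]
By \eqref{liouville}, the right side is unbounded in $k$, so all these norms are infinite.

If $Y$ had bounded variation, the norm with $q=\infty$ would be finite. If $Y$ differed from a step function by an element of $L^p$ with $1\le p<2$, the norm with $q=p/(p-1)$ would be finite by the Hausdorff--Young inequality. Both cases are excluded. \qed

\section{Conclusion}\label{sec:concl}

For weak shocks and dissipative first order schemes, the arithmetic of the speed affects how fast a discrete profile decays, but not whether it exists. Theorem~\ref{thm:tails}(b) also shows that no construction yielding integrable tails or bounded variation can reach all speeds.

We have not proved uniqueness, continuous dependence on the shock, or stability under perturbations of nonzero mass. Theorem~\ref{thm:apost} does not require the shock to be weak, so it would apply to a strong shock for which (L) and \eqref{ineqs} can be checked, perhaps by validated numerics as in \cite{GLMY21}. Schemes with dissipation of higher order violate (H2) and seem to require different norms.

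\appendix
\section{The Symmetrizer}\label{app}

Assumption (H1) is clearly open. For small $\xi$ and $u$ near $u_*$, the matrix $\sum_l\partial_lF(u,\dots,u)e^{il\xi}$ has simple eigenvalues. So $G_u(\xi)$ can be diagonalized smoothly in $\xi$, with uniform bounds. Its eigenvalues have squared moduli $1-2b_i(u)\xi^2+O(\xi^3)$ with $b_i$ continuous, and (H2) gives $b_i(u_*)>0$. Away from $\xi=0$ we use the continuity of the spectral radius. Hence (H2) holds uniformly near $u_*$.

\begin{lemma}\label{lem:symm}
In the coordinates of Section~\ref{sec:verif}, there is a trigonometric polynomial $J(\xi)=\sum_lJ_le^{il\xi}$ with real matrices $J_l$, such that $J(0)=I$ and
\[
|J(\xi)G_0(\xi)\zeta|^2\le|J(\xi)\zeta|^2-c\xi^2|\zeta|^2,\qquad |\xi|\le\pi,\quad \zeta\in\mathbb C^d .
\]
The constant $c$, the degree of $J$, and bounds for $J$ and $J^{-1}$ are uniform for $u_-$ near $u_*$.
\end{lemma}

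\begin{proof}
We first find a smooth periodic Hermitian matrix $H(\xi)>0$ such that
\begin{equation}\label{H}
H(0)=I,\qquad H-G_0^*HG_0\ge c\xi^2I .
\end{equation}
Near $\xi=0$ take $H=\Omega^*\Omega$, where $\Omega G_0\Omega^{-1}$ is diagonal and $\Omega(0)=I$. Away from zero take $H=\sum_{j\ge0}(G_0^*)^jG_0^j$, for which $H-G_0^*HG_0=I$. The conditions \eqref{H} are convex in $H$, so a partition of unity joins the two choices. By averaging $H(\xi)$ with $\overline{H(-\xi)}$, we make its Fourier coefficients real.

The function $H^{1/2}$ is smooth and has real Fourier coefficients. Take a long partial sum of its Fourier series. Add a small correction $J'+J''(e^{i\xi}-1)$, with real matrices $J'$ and $J''$, to restore the value and the first derivative at zero. The result $J$ satisfies $|J-H^{1/2}|\le c'\xi^2$, where $c'$ is as small as we wish. So $J^*J$ satisfies \eqref{H} with a smaller $c$. Every step is uniform in $u_-$.
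\end{proof}

Parseval's identity now gives \eqref{symm}.

\end{document}
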